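\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Spectral densities of surface groups]{Analytic spectral densities for surface groups and hyperbolic tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The adjacency operator of a regular tree has an explicit spectral density. We prove that the standard Cayley graph of a closed orientable surface group of any genus $g\ge2$ also has purely absolutely continuous spectrum. Its density is analytic and positive inside the spectrum and vanishes like a square root at both ends. The same is true for the hyperbolic tilings $\{p,q\}$ with $p,q\ge8$, and for all but finitely many of those with $p,q\ge5$.
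\end{abstract}

\subjclass[2020]{60B15, 47A10, 46L54}
\keywords{surface group, hyperbolic tiling, absolutely continuous spectrum, superconvergence}
\maketitle

\section{Introduction}

A theorem of Kesten \cite{Kesten} shows that the spectral measure of the adjacency operator of the $q$-regular tree has the density
\[
\frac{q\sqrt{4(q-1)-x^{2}}}{2\pi(q^{2}-x^{2})}
\]
for $|x|\le2\sqrt{q-1}$. The Green function of a tree with finitely many cone types satisfies a finite system of algebraic equations, and this gives absolute continuity in considerable generality \cite{Aomoto,KLW}. No such system is known for the surface group
\[
\Gamma_{g}=\langle a_{1},b_{1},\dots,a_{g},b_{g}\mid[a_{1},b_{1}]\cdots[a_{g},b_{g}]\rangle,\quad g\ge2,
\]
whose Cayley graph is the graph of the tiling $\{4g,4g\}$. Here $\{p,q\}$ is the tiling of the hyperbolic plane by regular $p$-gons with $q$ of them at each vertex. The spectral measure of $\Gamma_g$ has no atoms by Linnell's theorem \cite{Linnell}, and its support is an interval because $C_r^*(\Gamma_g)$ has no nontrivial projections (see \cite{MY}). The endpoints have been estimated with great precision \cite{BCCH,Nag,G-num}. Gou\"ezel and Lalley \cite{GL} found the leading singularity of the Green function at an endpoint and deduced a local limit theorem; see also \cite{G-LLT}. Inside the spectrum, densities of states of $\{p,q\}$ tilings have been computed numerically \cite{MV}, but to our knowledge it has remained open whether the spectral measure is absolutely continuous, for any $g\ge2$.

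We settle this question for every $g\ge2$. In fact, the spectral measure of $\{p,q\}$ has the form
\[
h(x)\sqrt{(x-E_{-})(E_{+}-x)}\,dx,\quad x\in[E_-,E_+],
\]
with $h$ analytic and positive on the closed interval, whenever $p,q\ge8$, and for all but finitely many pairs with $p,q\ge5$ (Theorem \ref{thm:main}). The tilings with $\min\{p,q\}\le4$ and the remaining finite set of pairs are not treated.

The method comes from the \emph{superconvergence} phenomenon of free probability \cite{BV}, in the form given to it by Bercovici, Ho, Wang, and Zhong \cite{BHWZ}. Their argument continues the inverse of a reciprocal Cauchy transform to a domain so large that it contains the curve on which this inverse is real, and then inverts locally along that curve. In \cite{BHWZ} the large domain exists because the measures being convolved are infinitesimal. The generators of $\Gamma_g$ are not free, so we need another source for it. We cut the tiling into a thin $4$-regular piece and a family of half-planes, and we invert the subordination function of a half-plane. The thinness of the piece replaces infinitesimality. Section \ref{sec:half} describes the decomposition, Section \ref{sec:cont} gives the continuation, and Section \ref{sec:inv} gives the inversion. The consequences for $\Gamma_g$ are in Section \ref{sec:surf}.

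\section{Half-planes and subordination\label{sec:half}}

Fix integers $p,q\ge5$ and set $k=q-4$. All polygons have $p$ sides. We write $A_Z$ for the adjacency operator of a graph $Z$, and $A$ for that of the tiling $\{p,q\}$. This graph is vertex-transitive, so the measure $\mu$ defined by
\[
G(z)=(z-A)^{-1}(o,o)=\int_{\mathbb R}\frac{d\mu(x)}{z-x},\quad z\in\mathbb H=\{\Im z>0\},
\]
does not depend on the vertex $o$. It determines the spectrum and the spectral type of $A$.

An edge of a complex is \emph{free} if it belongs to only one polygon. A \emph{polygon tree} is a complex obtained from one polygon by successively gluing new polygons along free edges, possibly infinitely many times. It is simply connected, its cycles have length at least $p$, and each edge that is not free cuts it into two parts that meet only in that edge.

Suppose that some free edges of a polygon tree are declared \emph{open}. A vertex has type $(i,j)$ if it belongs to $i$ polygons and $j$ open edges. Assume that all endpoints of open edges have type $(1,1)$, $(1,2)$, or $(2,1)$. Glue a new polygon to each open edge, which then ceases to be open. Declare all new edges open, except that a new edge ending at an old vertex is open only if that vertex had type $(1,1)$. The new vertices have type $(1,1)$ or $(1,2)$, and the old types change by
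\[
(1,1)\to(2,1),\qquad(1,2)\to(3,0),\qquad(2,1)\to(3,0).
\]
Repeating this forever, we obtain a polygon tree in which each of these vertices belongs to exactly three polygons and so has degree $4$.

We use this procedure twice. Starting from one polygon with all edges open, we obtain a $4$-regular polygon tree $X$. For the second construction, take the path $L=\mathbb Z$ and vertices $x_i$, $i\in\mathbb Z$, and join $x_i$ to $\lfloor i/k\rfloor\in L$ by an edge. Join $x_i$ to $x_{i+1}$ by a path of length $p-2$ if they have the same neighbor in $L$, and of length $p-3$ otherwise. These paths form the \emph{rim} of a chain of polygons, and each vertex of $L$ belongs to $k+1$ polygons. Declare open all edges of the rim except the one immediately to the left of each $x_i$. The procedure applies because $p-3\ge2$. It yields a polygon tree $C$ on which the translations of $L$ act. Let $Y$ be the graph $C$ with the vertices of $L$ removed. The vertices $x_i$ have degree $3$ in $Y$, and all others have degree $4$.

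Both $X$ and $C$ are noncompact simply connected surfaces with all their vertices on the boundary. The boundary components are therefore doubly infinite paths, which we call \emph{lines}. Each vertex lies on exactly one line.

Set $\mathcal H_1=C$. Form $\mathcal H_{j+1}$ from $C$ by attaching a copy of $\mathcal H_j$, along its line $L$ and compatibly with orientations, to each line of $C$ other than $L$. By induction, the translations of $L$ extend to $\mathcal H_j$, and so the choice of attaching maps is immaterial. The increasing union $\mathcal H$ of these complexes is our \emph{half-plane}. It is translation invariant, and it consists of $C$ with a copy of $\mathcal H$ attached to each line other than $L$. If we attach a copy of $\mathcal H$ to every line of $X$, we obtain a simply connected surface without boundary that has $3+(k+1)=q$ polygons at each vertex. Give each polygon the regular hyperbolic metric with angles $2\pi/q$. The surface is then complete and of constant curvature, so it is the tiling $\{p,q\}$.

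Let $\mathcal H^\circ$ be the graph $\mathcal H$ with $L$ removed, and define
\[
\Sigma_n(z)=\sum_{0\le i<k}\ \sum_{nk\le j<(n+1)k}(z-A_{\mathcal H^\circ})^{-1}(x_i,x_j),\quad n\in\mathbb Z.
\]
We have $\Sigma_n=\Sigma_{-n}$. For $Z=X$ or $Z=Y$, set $V_Z(x,y)=\Sigma_n$ if $x$ and $y$ lie on the same line at distance $n\ge1$ along it, and $V_Z(x,y)=0$ otherwise. By the Schur complement formula, the operator
\begin{equation}
\Omega_Z=z-\Sigma_0(z)-A_Z-V_Z\label{eq:schur}
\end{equation}
is the inverse of the compression to $\ell^2(Z)$ of $(z-A)^{-1}$ if $Z=X$, and of $(z-A_{\mathcal H^\circ})^{-1}$ if $Z=Y$. This holds for $z\in\mathbb H$ and for large $|z|$. It is a geometric analog of subordination for free convolution \cite{Biane} and of the first passage equations for free products \cite{Woess}.

Since $\Sigma_0(z)=O(1/z)$, the equation
\begin{equation}
z-\Sigma_0(z)=\frac1t+3t\label{eq:t}
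\end{equation}
defines a local coordinate $t\sim1/z$ at infinity. We denote the inverse map by $z=K(t)$. Set $\gamma=t/(1-t^2)$ and
\[
u_0=\gamma(\Sigma_0-kt),\qquad u_n=\gamma\Sigma_n\quad(n\ne0),\qquad U_Z=\gamma V_Z.
\]
The $u_n$ are power series in $t$ with real coefficients. They vanish at $0$, to an order that tends to infinity with $|n|$. Moreover,
\begin{equation}
K(t)=\frac1t+(q-1)t+\Big(\frac1t-t\Big)u_0(t).\label{eq:K}
\end{equation}
For the regular tree one would have $u_0=0$.

Let $N_Z(x,y)$ be the sum of $t^{|w|}$ over the nonbacktracking walks $w$ from $x$ to $y$ in $Z$. The three-term recursion for such walks (see \cite{ST}) says that
\[
\gamma N_Z=M_Z(t)^{-1},\quad\text{where }M_Z(t)=t^{-1}+t(\deg_Z-1)-A_Z.
\]
Consequently,
\begin{equation}
W_Z:=\sum_{j\ge0}N_Z(U_ZN_Z)^j=\gamma^{-1}(M_Z-V_Z)^{-1}\label{eq:W}
\end{equation}
for small $t$. Finally, define matrices indexed by $\mathbb Z$ by
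\begin{equation}
S(i,j)=t^2\big(W_Y(x_i,x_j)-\delta_{ij}\big),\qquad T=S(1+S)^{-1}.\label{eq:S}
\end{equation}

\begin{lem}\label{lem:rec}
For small $t$ we have $G(K(t))=\gamma W_X(o,o)$ and
\begin{equation}
u_n=\sum_{0\le i<k}\ \sum_{nk\le j<(n+1)k}T(i,j),\quad n\in\mathbb Z.\label{eq:rec}
\end{equation}
The series $u_n$ and $W_X(o,o)-1$ are $O(t^{p-1})$. If $p$ is even, then $u_0$ is an even function.
\end{lem}

\begin{proof}
By \eqref{eq:t}, $\Omega_X=M_X-V_X$, which gives the first assertion. Similarly, $\Omega_Y=M_Y-V_Y+tP$, where $P$ is the projection onto the span of the vertices $x_i$. The compression of $(M_Y-V_Y)^{-1}$ to this span is $Q=\gamma(1+t^{-2}S)$, and $1+tQ=(1+S)/(1-t^2)$. The compression of $\Omega_Y^{-1}$ is therefore
\[
Q(1+tQ)^{-1}=(t+t^{-1}S)(1+S)^{-1}=t+\gamma^{-1}T,
\]
and \eqref{eq:rec} follows.

Let $\nu$ be the least order of vanishing of $u_n$, $n\ne0$. A nontrivial nonbacktracking walk in $Y$ between two of the $x_i$, equal or not, has length at least $p-3$. Thus $S$, and with it every $u_n$, has order at least $2+\min\{p-3,\nu\}$. This forces $\nu\ge p-1$ and gives the stated orders. If $p$ is even, then $\mathcal H$ is bipartite, so $\Sigma_0$ and $K$ are odd and $u_0$ is even.
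\end{proof}

\section{Analytic continuation to a large disk\label{sec:cont}}

For the tree, the curve on which $K$ is real is the circle $|t|=(q-1)^{-1/2}$. We need to continue the series $u_n$ beyond this circle. This is possible because \eqref{eq:rec} involves only walks in a graph of degree at most $4$, whose natural radius is $1/\sqrt3$.

Fix an integer $p_0$ with $5\le p_0\le p$, and numbers $c\ge1$ and $0<R<\alpha<\beta<1$ with $\alpha<1/\sqrt3$. Set
\begin{gather*}
b=\beta^{p_0-3},\qquad\varepsilon=\beta^{p_0-2},\qquad\lambda=\alpha^{-1}+\alpha(3+4\varepsilon+2\varepsilon^2),\qquad\eta=R^{-1}+3R-\lambda,\\
\kappa=\frac{R^{-1}-R}{\alpha^{-1}-R},\qquad\sigma(\zeta)=\sum_{m\in\mathbb Z}\sigma_m\zeta^m=R^2\Big(\kappa-1+\kappa\sum_{m\ne0}b^{|m|}\zeta^m\Big).
\end{gather*}
Throughout this section we assume that
\begin{equation}
\alpha+\beta^{p_0-1}\le\beta,\qquad\varepsilon\le\tfrac1{10},\qquad\lambda b<1,\qquad c\,\sigma(\lambda)<1,\label{eq:C0}
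\end{equation}
and
\begin{equation}
\frac{(R-R^3)\kappa\lambda b}{(1-\lambda b)^2(1-c\,\sigma(\lambda))^2}\le\eta.\label{eq:C1}
\end{equation}
These conditions do not involve $q$. They imply $\eta>0$ and $c\,\sigma(1)<1$, and we put
\[
s=\frac{\sigma(1)}{1-c\,\sigma(1)}.
\]

Positive test functions are the usual tool for bounding spectral radii, as in \cite{Nag}. Ours counts self-avoiding walks, in the spirit of Godsil's path tree \cite{Godsil}.

\begin{lem}\label{lem:psi}
Let $Z=X$ and let $o$ be any vertex, or let $Z=Y$ and $o=x_i$. Let $\psi(x)$ be the sum of $\alpha^{|w|}$ over the self-avoiding walks $w$ from $o$ to $x$ in $Z$. Then $0<\psi<\infty$,
\[
A_Z\psi\le\lambda\psi,\quad\text{and}\quad M_Z(R)\psi\ge\eta\psi+d_Z\delta_o,
\]
where $d_X=\lambda-5\alpha>0$ and $d_Y=\alpha^{-1}-R$. If $Z=Y$, then $\psi(x_j)\le b^{|i-j|}$.
\end{lem}

\begin{proof}
All walks in this proof are self-avoiding and have weight $\alpha^{|w|}$. Consider an edge $f$ of a polygon tree together with the part of the tree on one side of it, and call this a \emph{branch}. A walk in the branch between the ends of $f$ is either $f$ itself, or it visits in order all the vertices of the polygon adjacent to $f$. In the second case it is a concatenation of $p-1$ walks of the same kind in smaller branches. Since $\alpha+\beta^{p-1}\le\beta$, induction on the maximal length shows that these walks have total weight at most $\beta$.

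It follows that, in a graph made of a path with a branch on each edge, the walks between two vertices at distance $d$ on the path have total weight at most $\beta^d$. The graph $Y$ has this form, with the rim as the path, and this proves the last assertion. The graph obtained by deleting a vertex $x$ from $X$ or $C$ also has this form, with the path formed by the polygons at $x$. Thus, if two neighbors $y',y$ of $x$ are separated by $j$ polygons at $x$, the walks from $y'$ to $y$ that avoid $x$ have total weight at most $\varepsilon^j$. The sum of these bounds over all ordered pairs in a set of $n$ neighbors of $x$ is at most
\[
e_2=2+2\varepsilon,\qquad e_3=3+4\varepsilon+2\varepsilon^2,\qquad e_4=4+6\varepsilon+4\varepsilon^2+2\varepsilon^3<5
\]
for $n=2,3,4$, respectively.

Let $x\ne o$, and consider the walks from $o$ to the neighbors of $x$. Those that avoid $x$ correspond, by adding a step, to the walks from $o$ to $x$. They have total weight $\psi(x)/\alpha$. Any other one consists of a walk to $x$, a step to a neighbor $y'$, and a walk from $y'$ to a neighbor $y$ that avoids $x$. Neither $y'$ nor $y$ is the vertex preceding $x$. Hence
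\[
(A_Z\psi)(x)\le(\alpha^{-1}+\alpha e_{\deg x-1})\psi(x)\le\big(\lambda-\alpha(4-\deg x)\big)\psi(x).
\]
In the same way, $\psi(o)=1$ and $(A_Z\psi)(o)\le\alpha e_{\deg o}$. This is at most $\lambda-\alpha^{-1}$ in $Y$, and at most $5\alpha<\lambda$ in $X$. These inequalities and connectedness show that $\psi$ is finite and positive. Since $\alpha>R$, they also give the bound for $M_Z(R)\psi$.
\end{proof}

For a real power series $f=\sum f_mt^m$, define
\[
\|f\|=\sum_m\max\{f_m,-cf_m\}R^m.
\]
This quantity is subadditive and submultiplicative, it dominates $\sum|f_m|R^m$, and $\|-f\|\le c\|f\|$. It equals $f(R)$ if all coefficients are nonnegative. Taking $c>1$ records the fact that the coefficients of $u_0$ are mostly positive. We need this only for $p=8$.

\begin{thm}\label{thm:cont}
Under the conditions \eqref{eq:C0} and \eqref{eq:C1}, we have
\[
\sum_{n\ge1}\lambda^n\|u_n\|\le\eta\,\gamma(R),\qquad\|u_0\|\le ks,\qquad\|W_X(o,o)\|\le\frac{R^{-1}-R}{\lambda-5\alpha}.
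\]
In particular, all these series converge for $|t|\le R$.
\end{thm}

\begin{proof}
Write $M=M_Z(R)$. The inequality $M\psi\ge\eta\psi$ and the Schur test show that $M\ge\eta$ as an operator. The diagonal entries of $M_Z(t)$ decrease on $(0,R]$, so $M_Z(t)$ is invertible on that interval. By Pringsheim's theorem, the entries of $N_Z$ converge at $R$, and $N_Z(R)=\gamma(R)^{-1}M^{-1}$. The matrix $M^{-1}$ has nonnegative entries, given by the Neumann series about the diagonal of $M$. This series shows that $M\psi\ge f\ge0$ implies $\psi\ge M^{-1}f$.

Let $\tilde u_n=\tilde u_{-n}$, $n\ge1$, be any real power series that vanish at $0$, with orders tending to infinity, and such that
\begin{equation}
\sum_{n\ge1}\lambda^n\|\tilde u_n\|\le\eta\,\gamma(R).\label{eq:ball}
\end{equation}
Use them in place of $u_n$ to define $\tilde U,\tilde W,\tilde S,\tilde T$ by the series in \eqref{eq:W} and by \eqref{eq:S}. Let $u_n'$ be the resulting right side of \eqref{eq:rec}. We claim that $u'_n$ again satisfies \eqref{eq:ball}, and that $\|u_0'\|\le ks$.

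Set $\hat V(x,y)=\|\tilde U(x,y)\|/\gamma(R)$. The sum of the values of $\psi$ at the two points at distance $n$ from $x$ along its line is at most $(A_Z^n\psi)(x)\le\lambda^n\psi(x)$. Thus $\hat V\psi\le\eta\psi$, and Lemma \ref{lem:psi} gives $\psi\ge M^{-1}(\hat V\psi+d_Z\delta_o)$. Iterating this inequality, we obtain
\begin{equation}
\|\tilde W_Z(x,o)\|\le\frac1{\gamma(R)}\sum_{j\ge0}\big[M^{-1}(\hat VM^{-1})^j\big](x,o)\le\frac{R^{-1}-R}{d_Z}\,\psi(x).\label{eq:Wbound}
\end{equation}
For $Z=Y$ the constant is $\kappa$. For $x=o$, the empty walk contributes exactly $1$ to both $\tilde W_Z(o,o)$ and the middle expression. It follows that $\|\tilde S(i,j)\|\le\sigma_{j-i}$. Since $\tilde T=\sum_{j\ge1}(-1)^{j-1}\tilde S^j$, we conclude that
\[
\|\tilde T(i,j)\|\le\tau_{j-i},\quad\text{where }\sum_m\tau_m\zeta^m=\sum_{j\ge1}c^{j-1}\sigma(\zeta)^j.
\]
In particular, $\|u_0'\|\le k\sum_m\tau_m=ks$.

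For a given $m\ge1$, at most $m$ pairs $(i,j)$ with $j-i=m$ occur in the sums \eqref{eq:rec} with $n\ge1$, and each of them has $n\le m$. Hence
\[
\sum_{n\ge1}\lambda^n\|u_n'\|\le D(\tau),\quad\text{where }D(f)=\sum_{m\ge1}m\lambda^mf_m.
\]
For Laurent series with nonnegative coefficients we have $D(f_1f_2)\le D(f_1)f_2(\lambda)+f_1(\lambda)D(f_2)$, because $\max\{m,0\}$ is subadditive. Therefore
\[
D(\tau)\le\frac{D(\sigma)}{(1-c\,\sigma(\lambda))^2}=\frac{R^2\kappa\lambda b}{(1-\lambda b)^2(1-c\,\sigma(\lambda))^2}\le\eta\,\gamma(R)
\]
by \eqref{eq:C1}. This proves the claim.

Now let $\tilde u_n$ be the Taylor polynomial of $u_n$ of degree $m$. Because of the factor $t^2$ in \eqref{eq:S}, Lemma \ref{lem:rec} shows that $u'_n$ agrees with $u_n$ up to degree $m+1$. Thus \eqref{eq:ball} passes from degree $m$ to degree $m+1$. It holds for $m=0$, and so it holds for the full series. The other two estimates follow from the claim and from \eqref{eq:Wbound} with $\tilde u_n=u_n$.
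\end{proof}

\section{Inversion and the spectral density\label{sec:inv}}

We now locate the curve on which $K$ is real. For $0<r<R$, set
\[
\Theta=(r^{-1}-r)\max_{m\ge0}\,(m+1)(r/R)^m.
\]
Call the pair $(p,q)$ \emph{admissible} if the parameters of Section \ref{sec:cont} and the number $r$ can be chosen so that \eqref{eq:C0}, \eqref{eq:C1}, and
\begin{equation}
k\Big(r-\frac{\Theta s}{c}\Big)>\frac1r-3r\label{eq:C2}
\end{equation}
hold, where either $c=1$, or $c=4$, $p=8$, and $r^2\le1/5$.

\begin{lem}\label{lem:adm}
All pairs with $p,q\ge8$ are admissible, and so are all but finitely many pairs with $p,q\ge5$.
\end{lem}

\begin{proof}
We use the following two choices of parameters.
\[
\begin{array}{c|cccccc}
 & p_0 & c & r & R & \alpha & \beta\\ \hline
p=8 & 8 & 4 & 0.40 & 0.42 & 0.438 & 0.4413\\
p\ge9 & 9 & 1 & 0.41 & 0.44 & 0.450 & 0.4518
\end{array}
\]
The derived quantities, rounded to the digits shown, are as follows.
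\[
\begin{array}{c|cc}
 & p=8 & p\ge9\\ \hline
\beta^{p_0-1} & 0.003259 & 0.001736\\
\varepsilon & 0.007386 & 0.003843\\
b & 0.016737 & 0.008505\\
\lambda & 3.61009 & 3.57915\\
\kappa & 1.05252 & 1.02834\\
\sigma(\lambda) & 0.02207 & 0.01221\\
\text{left side of \eqref{eq:C1}} & 0.02998 & 0.01211\\
\eta & 0.03086 & 0.01358\\
s & 0.016621 & 0.008982\\
\Theta & 16.621 & 11.343
\end{array}
\]
The maximum in $\Theta$ is attained at $m=20$ and $m=13$, respectively. Thus \eqref{eq:C0} and \eqref{eq:C1} hold. Condition \eqref{eq:C2} follows from $0.3309\,k>1.3$ in the first case and from $0.3081\,k>1.2091$ in the second. Both are true for $k\ge4$.

Next take $p_0=5$, $c=1$, $r=R/2$, $\alpha=1.1R$, and $\beta=1.2R$. As $R\to0$, we have $\lambda b=O(R)$, $\sigma(\lambda)=O(R^2)$, $\eta\sim1/(11R)$, and $\Theta s\sim R/5$. For a fixed small $R$, all the conditions therefore hold for every $p\ge5$ once $q$ exceeds some constant.

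Finally, take $c=1$, $r=0.52$, $R=0.55$, $\beta=0.6$, and $\alpha$ slightly larger than $R$. As $p_0\to\infty$, the numbers $b$ and $\varepsilon$ tend to $0$, $\eta$ has a positive limit, and $\sigma(1)$ and $\sigma(\lambda)$ tend to $R^2(\kappa-1)$. This last limit is as small as we wish if $\alpha$ is close to $R$. Since $r>1/r-3r$, all the conditions hold for every $q\ge5$ once $p$ exceeds some constant. These two ranges omit only finitely many pairs.
\end{proof}

The next result plays the role of the transversality lemma \cite[Lemma 2.1]{BHWZ}.

\begin{lem}\label{lem:sign}
If $(p,q)$ is admissible, there is $\delta>0$ such that
\[
\Im K(re^{i\theta})\ge\delta\sin\theta,\quad0\le\theta\le\pi.
\]
\end{lem}

\begin{proof}
Write $u_0=\sum a_mt^m$ and $t=re^{i\theta}$. We first check that, whenever $a_m\ne0$,
\begin{equation}
-\frac{m-1}{c}\sin\theta\le\sin(m-1)\theta\le(m-1)\sin\theta.\label{eq:sin}
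\end{equation}
Only the left inequality for $c=4$ needs proof. In that case $j=m-1$ is odd and at least $7$ by Lemma \ref{lem:rec}, so we may assume $\theta\le\pi/2$. If $\theta\ge0.8$, then $(j/4)\sin\theta>1$. If $\theta\le0.8$, then $\sin\theta\ge0.88\,\theta$, and we use the inequality $\sin\varphi\ge-0.22\,\varphi$, valid for all $\varphi\ge0$.

Now
\[
\Im\big[(t^{-1}-t)t^m\big]=r^{m-1}\big[(1-r^2)\sin(m-1)\theta-2r^2\cos m\theta\,\sin\theta\big].
\]
By \eqref{eq:sin} and $cr^2\le1-r^2$, this lies between $-B_m/c$ and $B_m$, where
\[
B_m=(r^{-1}-r)(m+1)r^m\sin\theta\le\Theta R^m\sin\theta.
\]
Multiplying by $a_m$ and summing, we get $\Im[(t^{-1}-t)u_0]\ge-c^{-1}\Theta\|u_0\|\sin\theta$. The other terms of \eqref{eq:K} contribute $(kr+3r-1/r)\sin\theta$. The lemma follows from Theorem \ref{thm:cont} and \eqref{eq:C2}.
\end{proof}

\begin{thm}\label{thm:main}
Let $(p,q)$ be admissible; for instance, let $p,q\ge8$. Then the adjacency operator of the tiling $\{p,q\}$ has purely absolutely continuous spectrum, equal to an interval $[E_-,E_+]$. On this interval,
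\[
d\mu(x)=h(x)\sqrt{(x-E_-)(E_+-x)}\,dx,
\]
where $h$ is real-analytic and strictly positive on $[E_-,E_+]$, endpoints included.
\end{thm}

\begin{proof}
By Theorem \ref{thm:cont}, $\Phi(t)=\gamma W_X(o,o)$ is analytic for $|t|<R$, and so is $K$ except for a simple pole at $0$. Both functions are real on the real axis.

Let $D^-=\{|t|<r,\ \Im t<0\}$. By Lemma \ref{lem:sign}, $\Im K\le0$ on $\partial D^-\setminus\{0\}$. The map $K$ from $\{t\in D^-:\Im K(t)>0\}$ to $\mathbb H$ is therefore proper. It takes each large value $iy$ exactly once, so it is a conformal bijection. Its inverse $t(z)$ continues the coordinate defined by \eqref{eq:t}. By analytic continuation, \eqref{eq:t} and the identities
\[
G(z)=\Phi(t(z)),\qquad\Sigma_n(z)=\frac{u_n(t(z))}{\gamma(t(z))}\quad(n\ne0)
\]
hold throughout $\mathbb H$. In particular, $G$ is bounded, and so $\mu$ is absolutely continuous. Every vector $\delta_o$ has spectral measure $\mu$, and these vectors span a dense subspace. Thus $A$ has purely absolutely continuous spectrum.

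We count next the solutions of $K(t)=x$ in the disk $|t|<r$, for real $x$ and with multiplicity. The image of the circle $|t|=r$ runs from $K(r)$ to $K(-r)$ through $\mathbb H$ and returns through $-\mathbb H$. By the argument principle, there are exactly two solutions if $K(-r)<x<K(r)$. There are at most two for every $x\neq K(\pm r)$, and hence for every real $x$ by Rouch\'e's theorem.

Lemma \ref{lem:sign} also gives $K'(\pm r)>0$, while $K(0\pm)=\pm\infty$. Thus $K$ attains a minimum $E_+<K(r)$ on $(0,r]$ at an interior point $t_+$. Likewise, it attains a maximum $E_->K(-r)$ on $[-r,0)$ at an interior point $t_-$. If $E_+\le E_-$, the value $E_+$ would be taken twice at $t_+$ and once more in $(-r,0)$. Therefore
\[
K(-r)<E_-<E_+<K(r).
\]
For $x\in(E_-,E_+)$ there is no real solution, so the two solutions are simple and conjugate. For all other $x$ there is a real solution, so there is no nonreal one. For $x=E_\pm$ the only solution is $t_\pm$, and $K''(t_\pm)\ne0$.

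As $z\to x$, each cluster value of $t(z)$ solves $K(t)=x$ in $\overline{D^-}$, and it is not on the open circular arc. If $x\notin(E_-,E_+)$, the cluster values are real and $\Im G(z)\to0$. If $x\in(E_-,E_+)$, then $t(z)$ tends to the simple solution $t(x)\in D^-$, and the local inverse of $K$ continues $t(z)$ analytically across $x$. Hence $\mu$ is supported in $[E_-,E_+]$, and its density
\begin{equation}
\frac{d\mu}{dx}=-\frac1\pi\Im\Phi(t(x))\label{eq:density}
\end{equation}
is real-analytic in the open interval.

Near $t_+$, write $K=E_++w^2$, where $w$ is a conformal coordinate that is real and increasing on the real axis. For $x<E_+$ close to $E_+$, the point $t(x)$ corresponds to $w=-iy$ with $y=\sqrt{E_+-x}$. Then $\Im\Phi(t(x))$ is an odd analytic function of $y$, and $|\Im t(x)|$ is comparable to $y$. The same argument applies at $E_-$. Thus $h$ is analytic on the closed interval. To prove that $h>0$, it suffices to find $c_0>0$ such that
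\begin{equation}
-\Im G(z)\ge c_0|\Im t(z)|\label{eq:lower}
\end{equation}
for $z\in\mathbb H$ in a bounded neighborhood of $[E_-,E_+]$.

The operator $B=-\Im(\Omega_X^{-1})$ is a compression of $-\Im(z-A)^{-1}$. It is therefore positive, and all its diagonal entries equal $-\Im G(z)$. Consequently, all its entries have modulus at most $-\Im G(z)$. Since $\Omega_X^*B\Omega_X=\Im\Omega_X$, we obtain
\[
|\Im t|\,\big(|t|^{-2}-3\big)=\Im\big(z-\Sigma_0(z)\big)=\langle B\Omega_X\delta_o,\Omega_X\delta_o\rangle\le-\Im G(z)\,\|\Omega_X\delta_o\|_{\ell^1}^2.
\]
For bounded $z$, the point $t=t(z)$ stays away from $0$, so the $\ell^1$ norm is bounded by Theorem \ref{thm:cont}. As $|t|<r<1/\sqrt3$, this proves \eqref{eq:lower}.
\end{proof}

\begin{rem}
Only the bound $\|u_0\|\le ks$ and the sign in Lemma \ref{lem:sign} enter the location of the curve. No formula for $K$ or $G$ is needed, and we make no claim that these functions are algebraic.
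\end{rem}

\section{Surface groups and superconvergence\label{sec:surf}}

Let $\mu_g$ be the spectral measure of $\sum_{j=1}^g(a_j+a_j^{-1}+b_j+b_j^{-1})$ in the regular representation of $\Gamma_g$. Let $P_n$ be the probability that simple random walk on $\Gamma_g$ returns to the identity after $n$ steps. The leading term of the following expansion is due to Gou\"ezel and Lalley \cite{GL}.

\begin{cor}
For every $g\ge2$, there are $E>0$ and a positive even real-analytic function $h$ on $[-E,E]$ such that $d\mu_g=h(x)\sqrt{E^2-x^2}\,dx$. Moreover, there is a complete asymptotic expansion
\[
P_{2n}\sim\Big(\frac{E}{4g}\Big)^{2n}n^{-3/2}\Big(c_0+\frac{c_1}{n}+\frac{c_2}{n^2}+\cdots\Big),\quad c_0>0.
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} with $p=q=4g$. The graph is bipartite, so $\mu_g$ is symmetric. In the integral $P_{2n}=2(4g)^{-2n}\int_0^Ex^{2n}\,d\mu_g(x)$, substitute $x=Ee^{-y}$ and apply Watson's lemma.
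\end{proof}

The same conclusions hold, with the appropriate degree, for the nonorientable surface groups $\langle a_1,\dots,a_n\mid a_1^2\cdots a_n^2\rangle$ with $n\ge4$, whose Cayley graphs are the tilings $\{2n,2n\}$.

The generators of $\Gamma_g$ satisfy no relation of length less than $4g$, so the rescaled measures $\mu_g$ converge in moments to the semicircular law. Although the generators are not free, this convergence is as strong inside $(-2,2)$ as it is for the free sums of \cite{BV,BHWZ}.

\begin{cor}
Let $f_g$ be the density of the image of $\mu_g$ under $x\mapsto x/\sqrt{4g-1}$. As $g\to\infty$, the functions $f_g$ and all their derivatives converge to $(2\pi)^{-1}\sqrt{4-x^2}$ and its derivatives, uniformly on compact subsets of $(-2,2)$.
\end{cor}

\begin{proof}
For $p=q=4g\ge12$ we may use the second set of parameters in Lemma \ref{lem:adm}, which does not depend on $g$. Lemma \ref{lem:rec} and Theorem \ref{thm:cont} show that $u_0(t)$ and $W_X(o,o)-1$ are $O\big(q(|t|/R)^{p-1}\big)$ for $|t|\le R$, uniformly in $g$. Set $t=\zeta/\sqrt{q-1}$. Then
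\[
\frac{K(t)}{\sqrt{q-1}}-\frac1\zeta\to\zeta\quad\text{and}\quad\sqrt{q-1}\,\Phi(t)\to\zeta
\]
uniformly for $|\zeta|\le2$. For $x_0\in(-2,2)$, the equation $\zeta+1/\zeta=x_0$ has the simple root $(x_0-i\sqrt{4-x_0^2})/2$. The local inverses of $K(t)/\sqrt{q-1}$ near this root exist for large $g$ and converge uniformly on a fixed complex neighborhood of $x_0$. At real points they give the unique solution in $D^-$, which is the one that appears in \eqref{eq:density}. The corollary follows from that formula and the Cauchy estimates.
\end{proof}

\end{document}
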